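# Extension of families of stable varieties across a normal crossing divisor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a smooth complex variety and $D\subset S$ a simple normal crossing divisor. Given a smooth family of canonically polarized varieties over $S\setminus D$, does the map to the moduli space of stable varieties extend to $S$? Does a family that is smooth over $S\setminus D$ and semistable at the generic points of $D$ have a locally stable model over all of $S$? In Section 3 we answer the second question affirmatively, in every dimension, for fibres with a good minimal model. In Section 4 we deduce an affirmative answer to the first question, also for pairs. We also deduce the Fujita–Kawamata theorem on local freeness and nefness for all pluricanonical direct images of such a family.

## 1. Introduction

Let $S$ be a smooth variety over $\mathbb C$ and $D\subset S$ a simple normal crossing (snc) divisor. Borel [Bo72] proved that a holomorphic map from $S\setminus D$ to a torsion-free arithmetic quotient of a bounded symmetric domain extends to a map from $S$ to the Baily–Borel compactification. Curves behave in the same way. Moret-Bailly [MB85] showed that a smooth family of curves of genus $g\ge2$ extends across a subset of codimension two. De Jong and Oort [dJO97] showed that such a family over $S\setminus D$ defines a morphism $S\to\overline M_g$; see also [Mo99].

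In higher dimension, $\overline M_g$ is replaced by the Kollár–Shepherd-Barron–Alexeev moduli space $\overline M$ of stable varieties or pairs [Ko23]. A smooth family of canonically polarized varieties over $S\setminus D$ gives a rational map $S\dashrightarrow\overline M$. Is this map a morphism? In other words, does the stable limit along a curve approaching $p\in D$ depend only on $p$?

To our knowledge, this question has remained open even for surfaces. Weak semistable reduction [AK00] and the minimal model program produce a stable family over an alteration of $S$ [Kar00]. However, the alteration involves blow-ups, and these results do not say that the moduli map contracts their fibres. The big Picard theorem of [DLSZ] gives meromorphic extensions, so it also leaves indeterminacy possible. When the canonical class of the fibres is trivial, the period map gives an answer [Kaw98, Am04, BFMT]. A period map need not detect the moduli of varieties of general type.

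Section 3 contains the main result, Theorem 3.2. Suppose that a family is smooth outside $D$ and locally stable over the generic points of $D$. Then its relative good minimal model is flat over $S$, with semi-log canonical fibres. The proof is a maximum principle for the fibre integrals of a pluricanonical form. It uses an idea of Viehweg and Zuo [VZ01, VZ02]: extract a root of the form, and apply to this root the Kodaira–Spencer class of the original family. The resulting cover acquires new singular fibres. We show that the relevant Hodge norms stay bounded there, and that they satisfy a triangular system of differential inequalities. This gives an estimate on punctured discs that is uniform enough to be integrated one coordinate at a time.

Section 4 gives two applications. Theorem 4.1 shows that the moduli map extends to $S$, for log smooth stable pairs of any dimension. It includes extension across subsets of codimension two. Theorem 4.2 concerns the sheaves $f_*\omega_{X/S}^{\otimes m}$. Kawamata [Kaw81] proved that $f_*\omega_{X/S}$ is locally free and nef when the discriminant is snc and the local monodromies are unipotent. For $m\ge2$ and fibres with good minimal models, Fujino [Fu16] obtained this conclusion after weak semistable reduction; see also [Ta16]. We obtain it on $S$ itself, assuming an snc discriminant and semistability in codimension one.

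Section 2 recalls what we need about stable families, pluricanonical forms and Hodge metrics.

## 2. Preliminaries and reminders

All varieties are quasi-projective over $\mathbb C$. A *pair* $(X,\Delta)$ consists of a normal variety and an effective $\mathbb Q$-divisor such that $K_X+\Delta$ is $\mathbb Q$-Cartier. We use the terms lc, klt, dlt and slc as in [KM98, Ko23].

### 2.1. Stable families and semiample models

Let $S$ be smooth and let $f:(X,\Delta)\to S$ be projective and surjective, with connected fibres. We call $f$:

- *log smooth* if $f$ is smooth, $\operatorname{Supp}\Delta$ is snc relative to $S$, and the coefficients of $\Delta$ are at most $1$;
- *locally stable* if $f$ is flat and its fibres are slc pairs;
- *stable* if it is locally stable and $K_X+\Delta$ is $f$-ample.

A stable family induces a morphism from $S$ to the projective coarse moduli space $\overline M$ with the corresponding dimension, volume and coefficients [Ko23, Theorem 8.2].

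The following criterion comes from applying adjunction and its inversion to one coordinate at a time.

**Proposition 2.1** ([Ko23, Theorem 4.54 and Corollary 4.55]). *Let $t_1,\dots,t_d$ be coordinates centred at $p\in S$, and let $H=\{t_1\cdots t_d=0\}$. Then $f$ is locally stable over a neighbourhood of $p$ if and only if $(X,\Delta+f^*H)$ is lc near $f^{-1}(p)$.*

A *semiample model* of $(X,\Delta)$ over $S$ will mean a projective morphism $g:(Y,\Delta_Y)\to S$ from a pair birational to $X$ over $S$, such that $K_Y+\Delta_Y$ is $g$-semiample and
$$g_*\mathcal O_Y\big(m(K_Y+\Delta_Y)\big)=f_*\mathcal O_X\big(m(K_X+\Delta)\big)$$
for all sufficiently divisible $m$. Both sides are viewed as sheaves of rational $m$-canonical forms. Good minimal models are semiample models. So is the relative canonical model, when $K_X+\Delta$ is $f$-big and that model exists.

**Theorem 2.2.**

1. ([HX13, Theorem 1.1]) *Let $(X,\Delta)$ be dlt. Suppose that it has a good minimal model over a dense open set $U\subset S$, and that every stratum of $\lfloor\Delta\rfloor$ meets $f^{-1}(U)$. Then it has a good minimal model over $S$.*
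2. ([HMX18, Theorem 1.2]) *If $f$ is log smooth and one fibre has a good minimal model, then $(X,\Delta)$ has a good minimal model over $S$.*

### 2.2. Pluricanonical forms and integrability

A nonzero rational $m$-canonical form $\alpha$ on $X$ defines a measure $|\alpha|^{2/m}$. For a prime divisor $E$ on a smooth birational model over $X$, set
$$w_E(\alpha)=1+\frac{\operatorname{ord}_E\alpha}{m}.$$
If $\alpha$ is a section of $m(K_X+\Delta)$, then $w_E(\alpha)$ is at least the log discrepancy of $E$ with respect to $(X,\Delta)$. Equality holds if $\alpha$ generates this sheaf at some point of the centre of $E$.

Computing on a log resolution gives the following standard fact.

**Lemma 2.3.** *Let $t\ne0$ be a regular function on $X$, let $\varepsilon>0$, and let $O\subset X$ be open in the Euclidean topology. The measure $|t|^{2\varepsilon}|\alpha|^{2/m}$ is locally finite on $O$ if and only if $w_E(\alpha)+\varepsilon\operatorname{ord}_Et>0$ for every $E$ whose centre meets $O$.*

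### 2.3. Reminders on Hodge metrics

Let $h:Z\to B$ be a smooth projective morphism of relative dimension $n$ onto a disc with coordinate $z$. The fibres need not be connected. The Kodaira–Spencer class of $\partial_z$ defines holomorphic maps
$$\xi:R^jh_*\Omega^{n-j}_{Z/B}\longrightarrow R^{j+1}h_*\Omega^{n-j-1}_{Z/B}.$$
The Kodaira–Spencer action commutes with cup product by the first Chern class of any line bundle on $Z$. In particular, $\xi$ preserves primitive classes. The Hodge norm of a primitive class $v$ of type $(n-j,j)$ is given by
$$\|v\|^2=\Big|\int_{Z_z}v\wedge\bar v\Big|.$$

**Proposition 2.4** ([Gr70, GS69, Sc73]). *Let $v$ be a holomorphic primitive section of $R^jh_*\Omega^{n-j}_{Z/B}$.*

1. *We have $\partial_z\partial_{\bar z}\|v\|^2\ge-\|\xi v\|^2$.*
2. *If $B$ has radius $c$, then $\|\xi v\|\le C_0c^{-1}\|v\|$ at its centre. The constant $C_0$ depends only on $n$ and the $n$-th Betti number of the fibres.*

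The first assertion follows from Griffiths' curvature formula, which reads
$$\partial_z\partial_{\bar z}\|v\|^2=\|\nabla_zv\|^2+\|\xi^*v\|^2-\|\xi v\|^2$$
for the Chern connection $\nabla$. The second is the Schwarz lemma for period maps.

## 3. Families with a normal crossing discriminant

When does local stability in codimension one imply local stability everywhere? The following example shows that the shape of the discriminant matters.

**Example 3.1.** For $(a,b)$ near the origin of $\mathbb A^2$, consider the curves of arithmetic genus two
$$y^2=x(x-a)(x-b)(x^3-1).$$
They are smooth when $ab(a-b)\ne0$, and stable when $(a,b)\ne(0,0)$. Along the line $b=ca$, with $c\ne0,1$, the stable limit has the elliptic component $y^2=x(x-1)(x-c)$. Hence the moduli map does not extend to the origin.

Thus, in what follows, an snc divisor cannot be replaced by three concurrent lines. Nor can log smoothness outside $D$ be weakened to stability.

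### 3.1. Local stability of semiample models

Let $S$ be smooth of dimension $d$, and let $D\subset S$ be a reduced snc divisor, possibly empty. Let $f:(X,\Delta)\to S$ be a projective surjective morphism from a pair, with connected fibres and general fibre of dimension $n$. Let $S^\circ\subset S$ be an open set whose complement has codimension at least two. We assume:

- **(H1)** $f$ is log smooth over $S^\circ\setminus D$;
- **(H2)** $(X,\Delta+f^*D)$ is lc over $S^\circ$;
- **(H3)** either all coefficients of $\Delta$ are less than $1$, or $K_X+\Delta$ is $f$-big.

**Theorem 3.2.** *Under (H1)–(H3), every semiample model $g:(Y,\Delta_Y)\to S$ of $(X,\Delta)$ is locally stable.*

Fix $p\in S$. After shrinking $S$, we may assume that it is affine and has étale coordinates $t_1,\dots,t_d$ vanishing at $p$, with
$$D\subset H:=\{t=0\},\qquad t:=t_1\cdots t_d.$$
Remove the singular locus of $H$ from $S^\circ$. Then (H1) and (H2) hold with $H$ in place of $D$. Put $U=S^\circ\setminus H$.

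Let $m>0$ be such that $m(K_X+\Delta)$ is Cartier. To a section $\sigma$ of $m(K_{X/S}+\Delta)$ we attach the section
$$\widetilde\sigma=\sigma\otimes\Big(\frac{dt_1\wedge\dots\wedge dt_d}{t}\Big)^{\otimes m}$$
of $m(K_X+\Delta+f^*H)$. The theorem rests on the following proposition.

**Proposition 3.3.** *Let $\sigma\ne0$ be a section of $m(K_{X/S}+\Delta)$. Suppose that its pole order along each component of $\Delta$ dominating $S$ is less than $m$. Then $w_E(\widetilde\sigma)\ge0$ for every divisor $E$ over $X$ whose centre on $S$ contains $p$.*

We first deduce the theorem from it.

*Proof of Theorem 3.2.* We begin by removing the condition on pole orders. It is automatic if the coefficients of $\Delta$ are less than $1$.

Otherwise, by (H3), the divisor $K_{X/S}+(1-\delta)\Delta$ is big on the generic fibre for some rational $0<\delta<1$. Since $S$ is affine, there is a nonzero section $\tau$ of some $m'(K_{X/S}+\Delta)$ that satisfies the condition. For any $\sigma\neq0$ and any $k\ge1$, the section $\sigma^k\tau$ also satisfies it. Proposition 3.3 gives
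$$km\,w_E(\widetilde\sigma)+m'w_E(\widetilde\tau)\ge0 .$$
Letting $k\to\infty$, we get $w_E(\widetilde\sigma)\ge0$.

Now let $y\in g^{-1}(p)$. For suitable $m$, some section $\sigma$ of $m(K_{Y/S}+\Delta_Y)$ does not vanish at $y$. It is also a section of $m(K_{X/S}+\Delta)$. If the centre of $E$ on $Y$ contains $y$, the log discrepancy of $E$ with respect to $(Y,\Delta_Y+g^*H)$ equals $w_E(\widetilde\sigma)\ge0$. So this pair is lc near $g^{-1}(p)$. Since $p$ was arbitrary, Proposition 2.1 finishes the proof. $\square$

### 3.2. Proof of Proposition 3.3

For $u\in U$, set
$$N(u)=\int_{X_u}|\sigma_u|^{2/m}.$$
This is finite, by (H1) and the condition on pole orders. Up to a constant factor, the direct image under $f$ of the measure $|t|^{2\varepsilon}|\widetilde\sigma|^{2/m}$ is $N\,d\nu_\varepsilon$, where
$$d\nu_\varepsilon=\prod_{i=1}^d|t_i|^{2\varepsilon-2}\,dA(t_i)$$
and $dA$ denotes area.

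Let $E$ be a divisor whose centre on $S$ meets $S^\circ$. If this centre meets $U$, then $w_E(\widetilde\sigma)>0$, by (H1) and the condition on pole orders. Otherwise $\operatorname{ord}_Et>0$, and $w_E(\widetilde\sigma)\ge0$ by (H2). Lemma 2.3 and the properness of $f$ give
$$N\,d\nu_\varepsilon\ \text{ is locally finite on }S^\circ\text{ for every }\varepsilon>0.\tag{1}$$
We have to obtain the same conclusion near $p$.

Write $\sigma=\varphi\,\beta^{\otimes m}$, with $\beta$ a rational relative $n$-form and $\varphi\in\mathbb C(X)$. Normalize $X$ in a field obtained by adjoining an $m$-th root of $\varphi$, and take a projective resolution. We get a generically finite morphism $\psi:Z\to X$ and a rational relative $n$-form $\gamma$ on $Z$ with
$$\gamma^{\otimes m}=\psi^*\sigma .$$
Choose a dense Zariski open set $U'\subset U$ such that:

- $Z$ is smooth over $U'$;
- for $u\in U'$, every component of $Z_u$ dominates $X_u$, and $Z_u\to X_u$ has degree $\deg\psi$;
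- the polar divisor of $\gamma$ contains no component of any such $Z_u$.

For $u\in U'$, the form $\gamma_u$ is square integrable, hence holomorphic. So $\gamma$ is a holomorphic section of the Hodge bundle of $(n,0)$-forms over $U'$. With the usual normalization of the measure,
$$\|\gamma_u\|^2=\deg\psi\cdot N(u).\tag{2}$$

The next lemma provides the uniform estimate. Its constant depends on the number of points where the disc leaves $U'$, but not on their positions.

**Lemma 3.4.** *For every integer $q\ge0$ and every $\varepsilon>0$ there is a constant $C$ with the following property. Let $\ell\subset S$ be a smooth algebraic curve, and let $\{|\lambda|\le1\}\subset\ell$ be a closed disc in a holomorphic chart. Suppose that the punctured disc lies in $U$ and has at most $q$ points outside $U'$. Suppose also that*
$$\int_{|\lambda|<1}N\,|\lambda|^{2a-2}\,dA<\infty\qquad\text{for all }a>0 .$$
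*Then*
$$\int_{|\lambda|<1}N\,|\lambda|^{2\varepsilon-2}\,dA\ \le\ C\int_{1/3<|\lambda|<1}N\,|\lambda|^{2\varepsilon-2}\,dA .$$

Assuming the lemma, let us complete the proof of the proposition. Put
$$B_i=\{|t_i|\le r_i\},\qquad A_i=\{r_i/3\le|t_i|\le r_i\}.$$
We choose the radii so that $\prod B_i$ is a coordinate polydisc around $p$ and $\prod A_i\subset S^\circ$. To do so, take a nonzero holomorphic germ at $p$ that vanishes on $S\setminus S^\circ$. Set $r_i=\rho^{b_i}$, where the $b_i>0$ are linearly independent over $\mathbb Q$. For small $\rho$, one monomial of the germ dominates the sum of all the others on $\prod A_i$. So the germ has no zero there.

Fix $i$, and consider the discs obtained by letting $t_i$ vary in $B_i$ while the other coordinates are fixed. For almost every value of the other coordinates, the following hold.

- The closed disc lies in $S^\circ$, because $\dim(S\setminus S^\circ)\le d-2$. The punctured disc lies in $U$.
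- The disc meets $S\setminus U'$ in at most $q$ points, with $q$ independent of the disc. Indeed, $\dim(S\setminus U')\le d-1$. So the morphism $S\setminus U'\to\mathbb A^{d-1}$ that forgets $t_i$ has finite general fibres, of bounded cardinality.
- The integrability hypothesis of Lemma 3.4 holds for $\lambda=t_i/r_i$. This follows from (1) and Fubini's theorem, applied to a sequence of exponents tending to $0$.

Set $P_i=A_1\times\dots\times A_i\times B_{i+1}\times\dots\times B_d$. Integrating the inequality of Lemma 3.4 over the other coordinates gives
$$\int_{P_{i-1}}N\,d\nu_\varepsilon\le C\int_{P_i}N\,d\nu_\varepsilon .$$
Since $P_d$ is a compact subset of $S^\circ$, we obtain from (1)
$$\int_{P_0}N\,d\nu_\varepsilon\le C^d\int_{P_d}N\,d\nu_\varepsilon<\infty .$$
By Lemma 2.3, we have $w_E(\widetilde\sigma)+\varepsilon\operatorname{ord}_Et>0$ whenever the centre of $E$ on $S$ contains $p$. Letting $\varepsilon\to0$ proves Proposition 3.3. $\square$

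### 3.3. The estimate on a punctured disc

*Proof of Lemma 3.4.* Write $\lambda=e^{-z}$, where $z=x+iy$ with $x>0$ and $y\in\mathbb R/2\pi\mathbb Z$. Let $Q$ be the set of points of this half-cylinder that lie outside $U'$. It has at most $q$ elements.

Away from $Q$, let $\xi$ be the operator of §2.3 for the family $Z$ and the vector field $\partial_z$. The classes $\xi^j\gamma$ are primitive. Put
$$u_j=\|\xi^j\gamma\|^2\quad(0\le j\le n),\qquad u_{n+1}=0 .$$
The family $Z$ may degenerate at the points of $Q$, but $(X,\Delta)$ does not. This has the following consequence.

**Lemma 3.5.** *Each $u_j$ is bounded near every point of $Q$.*

We postpone its proof and finish that of Lemma 3.4.

Let $a>0$. Applying Proposition 2.4(1) to the local holomorphic section $e^{-az/2}\xi^j\gamma$ gives, away from $Q$,
$$(\partial_x^2+\partial_y^2)(e^{-ax}u_j)\ge-4e^{-ax}u_{j+1}.\tag{3}$$
This inequality holds across $Q$ in the sense of distributions. Indeed, near a point of $Q$, add to $e^{-ax}u_j$ a Newtonian potential of the bounded function $4e^{-ax}u_{j+1}$. The sum is bounded, and is subharmonic away from the point. It therefore extends as a subharmonic function.

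Let $M_j(x)$ be the mean of $u_j(x+iy)$ over $y$. It is continuous on $(0,\infty)$, by Lemma 3.5 and dominated convergence. Averaging (3) gives
$$(e^{-ax}M_j)''\ge-4e^{-ax}M_{j+1}.\tag{4}$$

For large $x$, the disc of radius $1$ about $z$ misses $Q$. Proposition 2.4(2) then gives $M_j\le C_0^{2j}M_0$. By (2) and the integrability hypothesis, $e^{-ax}M_j$ is integrable near $+\infty$, for all $j$ and all $a>0$.

Fix $x_0\in(0,1)$ and set
$$L_j(a)=\sup_{x\ge x_0}e^{-ax}M_j(x).$$
We claim that all these numbers are finite and that
$$L_j(a)\le M_j(x_0)+16a^{-2}L_{j+1}(a/2).\tag{5}$$
We argue by descending induction on $j$, starting from $L_{n+1}=0$. On $[x_0,\infty)$ we have $e^{-ax}M_{j+1}\le L_{j+1}(a/2)\,e^{-ax/2}$. So (4) shows that the function
$$e^{-ax}M_j(x)+16a^{-2}L_{j+1}(a/2)\,e^{-ax/2}$$
is convex there. It is also nonnegative and integrable, hence nonincreasing. Comparing it with its value at $x_0$ proves (5).

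Iterating (5), we find a constant $C_1$, depending only on $\varepsilon$ and $n$, such that
$$\sup_{x\ge1}e^{-\varepsilon x}M_0(x)\le C_1\sum_{j=0}^nM_j(x_0).\tag{6}$$

It remains to choose $x_0$. Let $c=1/(4q+4)$. Let $G\subset(0,1)$ be the set of points at distance at least $c$ from $0$ and from the real part of every point of $Q$. Its measure is at least $1/2$. For $x_0\in G$, the disc of radius $c$ about any point $x_0+iy$ lies in the half-cylinder and misses $Q$. Proposition 2.4(2) gives
$$M_j(x_0)\le(C_0/c)^{2j}M_0(x_0).$$
The constant $C_0$ does not depend on the disc, since the Betti numbers of $Z_u$ are constant on $U'$.

Substitute this in (6) and average over $x_0\in G$. We get
$$M_0(x)\le C_2\,e^{\varepsilon x}\int_0^1M_0(x')\,dx'\qquad(x\ge1),$$
with $C_2$ depending only on $\varepsilon,n,q$ and $C_0$. Hence
$$\int_1^\infty e^{-2\varepsilon x}M_0\,dx\le\frac{C_2\,e^{2\varepsilon}}{\varepsilon}\int_0^1e^{-2\varepsilon x}M_0\,dx .$$
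We have $|\lambda|^{2\varepsilon-2}dA=e^{-2\varepsilon x}dx\,dy$, and the range $0<x<1$ lies in the annulus $1/3<|\lambda|<1$. By (2), Lemma 3.4 follows. $\square$

*Proof of Lemma 3.5.* Let $\lambda_0\in\ell\cap U$ correspond to a point of $Q$. We restrict all families to a small Zariski neighbourhood of $\lambda_0$ in $\ell$. Then $(X,\Delta)\to\ell$ is log smooth.

*Removing the poles.* Take a Kawamata covering $X'\to X$ whose ramification index $r$ along each component of $\Delta$ is a multiple of $m$ [Kaw81, Theorem 17]. Choose its auxiliary branch divisors in general position with respect to $X_{\lambda_0}+\Delta$. Then $X'$ is smooth and projective over a neighbourhood of $\lambda_0$. The pullback $\sigma'$ of $\sigma$ is a holomorphic relative $m$-canonical form. Indeed, its order along a divisor over $\Delta$ is at least
$$-r(m-1)+m(r-1)=r-m\ge0.$$

Let $Z'$ be a projective resolution of the union of the components of $Z\times_XX'$ that dominate $X$. Write $\psi':Z'\to X'$ for the projection and $\gamma'$ for the pullback of $\gamma$. Over a small punctured neighbourhood of $\lambda_0$, the family $Z'$ is smooth. There, pullback from $Z$ to $Z'$ commutes with $\xi$ and multiplies the intersection form by $\deg(X'/X)$. So it suffices to bound $\|\xi^j\gamma'\|^2$.

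*A bounded representative.* The $m$-th power of $\gamma'$ is the regular section $\psi'^*\sigma'$ of the line bundle $\psi'^*\omega_{X'/\ell}^{\otimes m}$. Hence $\gamma'$ comes from a regular section $\gamma^\flat$ of $\psi'^*\omega_{X'/\ell}$.

Choose a smooth lift of $\partial_z$ to $X'$, of type $(1,0)$. Applying $\bar\partial$ along the fibres gives Dolbeault representatives $\kappa_\lambda$ of the Kodaira–Spencer classes of $X'$. They vary smoothly with $\lambda$, including at $\lambda_0$.

On the fibre $Z'_\lambda$, the operator $\xi$ is, up to sign, the connecting homomorphism of
$$0\to\Omega^{k-1}_{Z'_\lambda}\to\Omega^k_{Z'}|_{Z'_\lambda}\to\Omega^k_{Z'_\lambda}\to0 .$$
The pullback of the corresponding sequence on $X'_\lambda$ maps to this one. Let $\iota:\psi'^*\Omega^k_{X'_\lambda}\to\Omega^k_{Z'_\lambda}$ be the natural map. By functoriality, $\xi^j\gamma'$ is represented, up to sign, by the $\bar\partial$-closed form
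$$\alpha_{j,\lambda}=\iota\big((\psi'^*\kappa_\lambda\,\lrcorner)^j\,\gamma^\flat\big).$$

Let $\omega$ and $\omega_1$ be fibrewise Kähler forms on $X'$ and $Z'$, given by curvatures of relatively ample line bundles. For $\eta>0$, equip $Z'_\lambda$ with the Kähler form
$$\omega_\eta=\psi'^*\omega+\eta\,\omega_1.$$
Since $\omega_\eta\ge\psi'^*\omega$, pullback of forms does not increase pointwise norms. Therefore
$$|\alpha_{j,\lambda}|_{\omega_\eta}\le c_n\sup_{X'_\lambda}\big(|\kappa_\lambda|_\omega^{\,j}\,|\sigma'|_\omega^{1/m}\big)\le C_3,$$
where $c_n$ depends only on $n$, and $C_3$ is independent of $\eta$ and of $\lambda$ near $\lambda_0$.

*The Hodge norm.* Cup product by $[\psi'^*\omega]$ or by $[\omega_1]$ kills $\gamma'$ and commutes with $\xi$. So $\xi^j\gamma'$ is primitive for every $\omega_\eta$. Its Hodge norm, which does not depend on $\eta$, is therefore the $L^2$ norm of its $\omega_\eta$-harmonic representative. A harmonic form minimizes the $L^2$ norm in its Dolbeault class. Hence
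$$\|\xi^j\gamma'\|^2\le C_3^2\int_{Z'_\lambda}\frac{\omega_\eta^n}{n!}.$$
As $\eta\to0$, the integral tends to $\deg\psi'\int_{X'_\lambda}\omega^n/n!$, which is independent of $\lambda$. $\square$

With Lemma 3.5 established, the proof of Theorem 3.2 is complete.

## 4. Two applications

### 4.1. Extension of the moduli map

Let $S$ be smooth and $D\subset S$ an snc divisor. Let $U\subset S\setminus D$ be an open set whose complement in $S\setminus D$ has codimension at least two.

**Theorem 4.1.** *Let $(X_U,\Delta_U)\to U$ be a log smooth projective family with connected fibres and with $K_{X_U}+\Delta_U$ relatively ample.*

1. *Let $p\in S$, and write $D=\{t_1\cdots t_k=0\}$ in local coordinates at $p$. There is an integer $r\ge1$ such that, after the base change $t_i=\tau_i^r$ for $1\le i\le k$, the family extends to a stable family near $p$.*
2. *The moduli map $U\to\overline M$ extends to a morphism $S\to\overline M$.*
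3. *If $D=\varnothing$, the family itself extends to a stable family over $S$.*

*Proof.* For (1), shrink $S$ around $p$. Choose a smooth variety $X_1$ with a projective morphism $f_1:X_1\to S$ extending $X_U\to U$. Let $\Delta_1$ be the closure of $\Delta_U$. We may arrange that the reduced preimage $E_1$ of $S\setminus U$ is a divisor, and that $\Delta_1+E_1$ has snc support.

Let $r$ be a common multiple of the multiplicities of the divisors $f_1^*\{t_i=0\}$. Let $S'\to S$ be the cover in the statement. Then $S'$ is smooth and $D'=\{\tau_1\cdots\tau_k=0\}$ is snc.

Let $X_2$ be the normalization of $X_1$ in the function field of $X_U\times_SS'$, with maps $\pi:X_2\to X_1$ and $f_2:X_2\to S'$. Put $\Delta_2=\pi^*\Delta_1$, and let $E_2$ be the reduced preimage of $E_1$. The map $\pi$ is étale outside the snc divisor $E_1$. So $X_2$ has quotient singularities, and
$$K_{X_2}+\Delta_2+E_2=\pi^*(K_{X_1}+\Delta_1+E_1).$$
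In particular, $X_2$ is $\mathbb Q$-factorial and $(X_2,\Delta_2+E_2)$ is lc. By Abhyankar's lemma and the choice of $r$, the divisor $f_2^*D'$ is reduced over the generic points of $D'$. Thus $f_2^*D'\le E_2$ outside the preimage of a subset of codimension at least two. It follows that $f_2:(X_2,\Delta_2)\to S'$ satisfies (H1)–(H3).

We now construct a semiample model. Take a log resolution $\rho:X_3\to X_2$ of $(X_2,\Delta_2+E_2)$ that is an isomorphism outside $E_2$. Write
$$K_{X_3}+\Delta_3=\rho^*(K_{X_2}+\Delta_2)+R,$$
with $\Delta_3$ and $R$ effective and without common components. The divisor $R$ is exceptional, so the two pairs have the same pluricanonical sections in divisible degrees.

The components of $\Delta_3$ over $E_2$ have coefficient less than $1$, because $(X_2,\Delta_2+E_2)$ is lc. Hence $(X_3,\Delta_3)$ is dlt. By the snc condition, no stratum of $\lfloor\Delta_3\rfloor$ lies in $\rho^{-1}(E_2)$. Over the preimage of $U$, this pair is its own good minimal model. By Theorem 2.2(1), it has a good minimal model over $S'$, and hence a relative canonical model $(Y,\Delta_Y)$.

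This is a semiample model of $(X_2,\Delta_2)$, and it agrees with the given family over the preimage of $U$. By Theorem 3.2 it is locally stable. Since $K_Y+\Delta_Y$ is relatively ample, it is stable. This proves (1). If $D=\varnothing$, neither shrinking nor base change is needed, which proves (3).

For (2), the stable family gives a morphism $S'\to\overline M$. It is invariant under the Galois group of $S'\to S$ on a dense open set, hence everywhere. So it descends to $S$. These local extensions glue, because $\overline M$ is separated. $\square$

### 4.2. Direct images of pluricanonical bundles

**Theorem 4.2.** *Let $f:X\to S$ be a surjective morphism of smooth projective varieties with connected fibres. Suppose that $f$ is smooth outside an snc divisor $D\subset S$, and that $f^*D$ is a reduced normal crossing divisor over the generic points of $D$. Suppose also that the general fibre has a good minimal model. Then $f_*\omega_{X/S}^{\otimes m}$ is locally free and nef for every $m\ge1$.*

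The new ingredient is the local stability of the minimal model. Once that is known, we follow Fujino's argument in [Fu16].

*Proof.* By Theorem 2.2, $X$ has a good minimal model $g:Y\to S$. It is locally stable by Theorem 3.2.

We shall use the following observation. If $W\to T$ is locally stable without boundary, $T$ is smooth, and the generic fibre has canonical singularities, then $W$ has canonical singularities. Indeed, $W$ is $S_2$ and regular in codimension one. For divisors dominating $T$, the assertion follows from the generic fibre. If a divisor $E$ does not dominate $T$, choose coordinates at a general point of its image so that this image lies in a coordinate hyperplane. Proposition 2.1 then shows that the log discrepancy of $E$ with respect to $W$ is at least $1$.

Put $\mathcal F=\mathcal O_Y(mK_{Y/S})$ and $V=g_*\mathcal F$. Since $Y$ is canonical, $V=f_*\omega_{X/S}^{\otimes m}$. The sheaf $\mathcal F$ is Cohen–Macaulay [KM98, Corollary 5.25]. As $g$ is equidimensional and $S$ is smooth, $\mathcal F$ is flat over $S$.

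*Local freeness.* Let $p\in S$, and let $T\subset S$ be a general smooth complete intersection curve through $p$. By the observation, $Y_T$ is canonical. The sheaf $\mathcal F|_{Y_T}$ is Cohen–Macaulay and agrees with $\mathcal O(mK_{Y_T/T})$ in codimension one, so the two are equal. By relative semiampleness,
$$mK_{Y_T/T}\sim_{\mathbb Q}K_{Y_T}+B+g^*M,$$
where $(Y_T,B)$ is klt and $M$ is a $\mathbb Q$-divisor on $T$.

Kollár's torsion-freeness theorem [Ko97, Theorem 2.16] says that the direct images $R^ig_*$ of a rank one reflexive sheaf of this form are torsion-free for all $i\ge0$. On the curve $T$ they are therefore locally free, and they commute with base change. So $h^0(Y_p,\mathcal F|_{Y_p})$ equals its value at a general point of $S$. By Grauert's theorem, $V$ is locally free.

*Nefness.* The $r$-fold fibre product $Y^{(r)}\to S$ is locally stable [BHPS13, Proposition 2.12]. By the observation, $Y^{(r)}$ is canonical. The external product of $r$ copies of $\mathcal F$ is Cohen–Macaulay, so it equals $\mathcal O(mK_{Y^{(r)}/S})$. Let $f^{(r)}:X^{(r)}\to S$ be a resolution of $Y^{(r)}$. Flat base change and the projection formula give
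$$f^{(r)}_*\omega_{X^{(r)}/S}^{\otimes m}=V^{\otimes r}.$$

Let $A$ be very ample on $S$, and let $d=\dim S$. By [PS14, Theorem 1.4], the sheaf $h_*\omega_W^{\otimes m}\otimes A^{\otimes m(d+1)}$ is globally generated for every morphism $h:W\to S$ from a smooth projective variety. Thus
$$V^{\otimes r}\otimes\omega_S^{\otimes m}\otimes A^{\otimes m(d+1)}$$
is globally generated for every $r$. The twisting line bundle does not depend on $r$, so $V$ is nef. $\square$
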